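\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cN}{{\mathcal{N}}}
\newcommand{\fB}{{\mathfrak{B}}}
\newcommand{\fC}{{\mathfrak{C}}}
\newcommand{\fP}{{\mathfrak{P}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\bM}{{\mathbb{M}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\rT}{{\mathrm{T}}}
\DeclareMathOperator{\Tr}{Tr}

\title[Cones of positive maps detecting entanglement]
{The size of cones of positive maps\\ that detect entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\fP$ be the cone of positive maps on the $d\times d$ matrices and fix
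$0<\varepsilon<1$. We prove that the smallest semidefinite representation of a
subcone of $\fP$ which detects all states at one-way LOCC distance greater than
$\varepsilon$ from the separable states has size $d^{\Theta(\log d)}$. The lower
bound holds for the trace distance as well. In particular, every subcone of
polynomial size misses a PPT state which is almost perfectly distinguishable
from each separable state.
\end{abstract}
\maketitle

\section{Introduction}
We first fix the language. The dual of a convex cone $\fC$ in a finite dimensional
real space is denoted by $\fC^\circ$. A {\em semidefinite representation of size
$N$} of $\fC$ is an equality
$$\fC=\pi\bigl(\cL\cap\fB(\bC^N)_+\bigr),$$
where $\cL$ is a real space of selfadjoint $N\times N$ matrices and $\pi$ is a
linear map on $\cL$. The least such $N$ is the {\em size} of $\fC$. Block diagonal
matrices show that the size of $\fC_1+\fC_2$ is at most the sum of the sizes. We
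use representations only through the following standard fact (cf. \cite{GPT13}).

\begin{lemma}\label{l:fact}
Let $\fC$ have size at most $N$. There are $A_x,B_y\in\fB(\bC^N)_+$ such that
$\langle x,y\rangle=\Tr(A_xB_y)$ for all $x\in\fC$ and $y\in\fC^\circ$. If $\fC$
spans the ambient space, then $\fC^\circ$ has size at most $N$.
\end{lemma}
\begin{proof}
After compressing to the range of a positive element of $\cL$ of maximal rank, we
may assume that $\cL$ contains a positive definite matrix. Let $A_x$ be a positive
preimage of $x$. By Krein's extension theorem, $y\in\fC^\circ$ if and only if
$\langle\pi(\cdot),y\rangle$ is the restriction to $\cL$ of $\Tr(\,\cdot\,B_y)$ for
some $B_y\geq0$. If $\pi$ is onto, this exhibits $\fC^\circ$ as a linear image of the
cone of positive matrices orthogonal to $\ker\pi$.
\end{proof}

Let $\cK$ and $\cH$ be Hilbert spaces of dimension $d$. Let $\fP$ be the cone of
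positive maps $\fB(\cK)\to\fB(\cH)$ and $\fS$ the cone of separable operators on
$\cH\otimes\cK$. The two cones are mutually dual under the pairing
$\langle\phi,X\otimes Y\rangle=\Tr(\phi(Y)X^\rT)$. We identify $\phi$ with the operator
$C_\phi$ given by $\langle\phi,Z\rangle=\Tr(C_\phi Z)$, so that completely positive
maps correspond to positive operators. A {\em state} is a positive operator of
trace one. A cone $\fC\subset\fP$ {\em detects} a state $\omega$ if
$\langle\phi,\omega\rangle<0$ for some $\phi\in\fC$.

A {\em one-way test} is an operator $Q=\sum_iE_i\otimes F_i$, where $E_i\geq0$,
$\sum_iE_i=I$ and $0\leq F_i\leq I$. The {\em one-way LOCC distance} of a state
$\omega$ from the separable states is
$$D_\to(\omega)=\min_\sigma\,\sup_Q\,\Tr\bigl(Q(\omega-\sigma)\bigr),$$
where $\sigma$ runs over separable states and $Q$ over one-way tests. Allowing all
$0\leq Q\leq I$ gives the trace distance $D_{\rm tr}(\omega)$. Thus
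$D_\to\leq D_{\rm tr}\leq1$. Let $N_\to(d,\varepsilon)$ be the least size of a cone
$\fC\subset\fP$ which detects every state with $D_\to(\omega)>\varepsilon$. Define
$N_{\rm tr}(d,\varepsilon)$ in the same way, so that $N_{\rm tr}\geq N_\to$.

Marciniak \cite{Mar13} proved that all maps $X\mapsto AXA^*$ and
$X\mapsto AX^\rT A^*$ are exposed in $\fP$, as a step towards describing $\fP$ by its
exposed points. These maps generate the cone of decomposable maps. That cone has size
at most $2d^2$, and the states it does not detect are the PPT states. One would like
to add enough further maps to detect all entanglement, while keeping a usable
description. For $d\geq3$ no cone of finite size does this exactly \cite{Faw21}. The
numbers $N_\to$ and $N_{\rm tr}$ measure the cost of doing it to a fixed accuracy.

The symmetric extension criterion \cite{DPS04} gives upper bounds. For fixed
$\varepsilon$ one has $N_\to\leq d^{O(\log d)}$ by the theorem of Brand\~ao,
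Christandl and Yard \cite{BCY11}, and $N_{\rm tr}\leq\exp O(\sqrt d\log d)$ by
\cite{JWX26}. Lower bounds for particular kinds of criteria were obtained in
\cite{BS10,AS17}. Harrow, Natarajan and Wu \cite{HNW19} showed that the hierarchy of
\cite{DPS04} needs level $\log d/(\log\log d)^{O(1)}$ for constant accuracy in trace
distance. For arbitrary semidefinite representations they obtained a
quasipolynomial bound, but only at accuracy $O(d^{-2})$. Gharibian, Hecht and Rudolph
\cite{GHR26} improved this to $d^{\,c\min\{\varepsilon^{-1/3},\,d^\theta\}}$, for small
$\varepsilon$ and $\theta<2/7$. This is the best general bound known to us, and for
fixed $\varepsilon$ it is polynomial in $d$. Under the Exponential Time Hypothesis,
running time $d^{(\log d)^{1-o(1)}}$ is necessary for the corresponding optimization
problems \cite{HM13,NZ23}.

Our aim is to determine the order of $\log N_\to(d,\varepsilon)$ for every fixed
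$\varepsilon<1$. This shows, with no complexity assumption and no loss of
$\log\log d$ factors, that the bound of \cite{BCY11} is optimal among all
semidefinite representations, up to the constant in the exponent.

The proof has two parts. The first (Lemmas \ref{l:two}--\ref{l:random}) shows that
maximizing a cubic word in an $n\times n$ orthogonal matrix requires size
$\exp(cn^2)$, even approximately. It belongs to the line of work begun in
\cite{LRS15}, in which exponential and nearly exponential bounds were recently
obtained for matchings \cite{OAI26} and for constraint satisfaction \cite{KL26}. In
particular, the idea of factorizing a noise-smoothed positive factor and controlling
its high Fourier degrees appears in \cite{KL26}, and the evaluation at planted points
is a form of pseudo-calibration \cite{BHK19}. We claim no priority for these
principles. We need a version without logarithmic losses, and prove it in full.

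The second part (Lemmas \ref{l:gadget}--\ref{l:test}) expresses this problem, which
has $n^2$ variables, by a one-way test on only $O(n)$ qubits. One party stores a matrix
in the correlations of a fermionic state, as in \cite{SPW15,ZR24}. The other party
certifies that the matrix is nearly orthogonal and nearly satisfies some linear
equations. Measuring in a complementary basis to prevent cheating goes back to the
uniformity tests of \cite{CD10,NZ23}, and the final amplification uses separability of
the test, as in \cite{HM13}.

\section{Main result}
Logarithms are natural. The letters $c$ and $C$ denote positive absolute constants
whose values may change.

\begin{theorem}\label{t}
Let $0<\varepsilon<1$ and $r=\log\frac{2}{1-\varepsilon}$. If $\log d\geq Cr^2$, then
$$\exp\left(\frac{c\,(\log d)^2}{r^2}\right)\leq N_\to(d,\varepsilon)\leq
\exp\left(\frac{C(\log d)^2}{\varepsilon^2}\right).$$
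In particular, the lower bound holds for $N_{\rm tr}(d,\varepsilon)$.
\end{theorem}

The upper bound is that of \cite{BCY11}. The new assertion is the lower bound.

\begin{corollary}\label{c}
Let $d\geq2$ and $k\geq1$. Every cone $\fC\subset\fP$ of size at most $d^k$ fails to
detect some PPT state $\omega$ with
$$D_{\rm tr}(\omega)\geq D_\to(\omega)\geq1-2\exp\bigl(-c\sqrt{(\log d)/k}\bigr).$$
\end{corollary}
\begin{proof}
Adding the decomposable maps to $\fC$ gives a cone of size at most $d^{4k}$. Apply
Theorem \ref{t} with $r=c\sqrt{(\log d)/k}$ and $c$ small. If $r\leq\log2$ there is
nothing to prove.
\end{proof}

By Lemma \ref{l:fact} these bounds also apply to all outer semidefinite
approximations of $\fS$. For example, level $k$ of the hierarchy of \cite{DPS04}, with
all partial transpositions imposed, has size $d^{O(k)}$. Hence each level
$k=o(\log d)$ accepts states at distance $1-o(1)$ from the separable states. The same
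is true of a system of conditions $(\mathrm{id}\otimes\psi_i)(\omega)\geq0$, where
$\psi_i:\fB(\cK)\to\fB(\bC^{n_i})$ are any positive maps with
$\sum_in_i=d^{o(\log d)}$.

We do not determine the order of $\log N_{\rm tr}$. The question raised in
\cite{GHR26}, whether it grows like a power of $d$, is not settled here.

We need several lemmas. As usual $\Vert A\Vert_2=(\Tr A^*A)^{1/2}$, while
$\Vert\cdot\Vert$ is the operator norm of a matrix or the Euclidean norm of a vector.
The cube $\{\pm1\}^\nu$ carries the uniform measure. A matrix valued function on the
cube has an expansion $F(g)=\sum_S\widehat F(S)g^S$, where
$g^S=\prod_{i\in S}g_i$, and we put $\Vert F\Vert_{L_p}=(\bE\Vert F(g)\Vert_2^p)^{1/p}$.
The expansion defines $F(\xi)$ for all $\xi\in[-1,1]^\nu$. This value is the
expectation of $F(g)$ when the signs $g_i$ are independent with means $\xi_i$. We
write $T_\rho F(g)=F(\rho g)$.

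\begin{lemma}\label{l:two}
Let $1<p\leq2$ and $0<\rho\leq2^{-14}(p-1)$. Let $P,H$ be matrices with $P\pm H\geq0$.
There is a positive block matrix $\Delta=(\Delta_{ij})_{i,j=0}^1$ such that
$$\Delta_{00}+\tfrac x8(\Delta_{01}+\Delta_{10})+\tfrac1{64}\Delta_{11}=P+\rho xH
\qquad(x=\pm1)$$
and $2\Tr\Delta^p\leq\Tr(P+H)^p+\Tr(P-H)^p$.
\end{lemma}
\begin{proof}
Put $\theta=p-1$, $P_\pm=P\pm\rho H$ and
$$a=\tfrac12\bigl(P_+^{1/2}+P_-^{1/2}\bigr),\qquad
b=\tfrac12\bigl(P_+^{1/2}-P_-^{1/2}\bigr),\qquad
\Delta=\begin{pmatrix}a\\8b\end{pmatrix}\begin{pmatrix}a&8b\end{pmatrix}.$$
The required identity says that $(a\pm b)^2=P_\pm$. Since $a^2+b^2=P$, the nonzero
eigenvalues of $\Delta$ are those of $P'=P+63b^2$, and $P'\leq64P\leq128P_+$. By
convexity of $X\mapsto\Tr X^p$ and operator monotonicity of $t^\theta$,
\begin{equation}\label{e:loss}
\Tr\Delta^p-\Tr P^p\leq63p\Tr\bigl((P')^\theta b^2\bigr)
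\leq2^{13}p\Tr(P_+^\theta b^2).
\end{equation}
For $\alpha,\beta\geq0$, not both zero, the mean value theorem gives
$$(\alpha^\theta-\beta^\theta)(\alpha-\beta)\geq
\theta\max(\alpha,\beta)^{\theta-1}(\alpha-\beta)^2\geq
\theta\alpha^\theta(\sqrt\alpha-\sqrt\beta)^2.$$
Sum this over the eigenvalues $\alpha$ of $P_+$ and $\beta$ of $P_-$, with the squared
moduli of the inner products of the eigenvectors as weights. The result is
$$\Tr\bigl((P_+^\theta-P_-^\theta)(P_+-P_-)\bigr)\geq4\theta\Tr(P_+^\theta b^2).$$
The function $f(t)=\frac12\bigl(\Tr(P+tH)^p+\Tr(P-tH)^p\bigr)$ is even and convex on
$[-1,1]$, and the left side above equals $4\rho f'(\rho)/p$. Therefore
$$f(1)-f(0)\geq(1-\rho)f'(\rho)\geq\frac{p\theta}{2\rho}\Tr(P_+^\theta b^2)
\geq2^{13}p\Tr(P_+^\theta b^2).$$
Together with (\ref{e:loss}) this gives $\Tr\Delta^p\leq f(1)$.
\end{proof}

\begin{lemma}\label{l:smooth}
Let $k\geq1$ be an integer, let $q\geq2$ satisfy $e\nu/k\leq e^q$, and put
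$\rho=2^{-14}/q$. Let $A:\{\pm1\}^\nu\to\fB(\bC^N)_+$ satisfy $\Tr A(g)\leq1$ for all
$g$. There is $F:\{\pm1\}^\nu\to\fB(\bC^N)_+$ of degree at most $2k$ such that
$$\Vert F-T_\rho A\Vert_{L_2}\leq3\sqrt N\,e^{-k}.$$
\end{lemma}
\begin{proof}
Let $p=q/(q-1)$. For $i=0,\ldots,\nu$ and $y\in\{\pm1\}^{\nu-i}$ we construct positive
matrices $\Delta^{(i)}(y)$, with $N\times N$ blocks indexed by
$S,T\subset\{1,\ldots,i\}$, such that
$$\sum_{S,T}8^{-|S|-|T|}x^Sx^T\Delta^{(i)}_{ST}(y)=A(\rho x,y)\quad(x\in\{\pm1\}^i),
\qquad\bE_y\Tr\Delta^{(i)}(y)^p\leq1.$$
Start with $\Delta^{(0)}=A$. Given $\Delta^{(i)}$, obtain $\Delta^{(i+1)}(y)$ from Lemma
\ref{l:two} applied to $P\pm H=\Delta^{(i)}(\pm1,y)$. The two conclusions of that lemma
preserve the two properties.

Let $\Delta=\Delta^{(\nu)}$, let $V_S$ be the block rows of $\Delta^{1/2}$, and put
$U(g)=\sum_S8^{-|S|}V_Sg^S$. Then $UU^*=T_\rho A$, so $\Vert U(g)\Vert_2\leq1$. Let $U_j$
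be the homogeneous part of $U$ of degree $j$. Since $\Tr\Delta^p\leq1$, H\"older's
inequality gives, for $j>k$,
$$64^j\Vert U_j\Vert_{L_2}^2=\sum_{|S|=j}\Tr\Delta_{SS}\leq
\left(N\binom\nu j\right)^{1/q}\leq\sqrt N\left(\frac{e\nu}k\right)^{j/q}
\leq\sqrt N\,e^j.$$
Bonami's inequality $\Vert U_j\Vert_{L_4}\leq3^{j/2}\Vert U_j\Vert_{L_2}$
\cite[Chapter 9]{OD14} extends from scalar to Hilbert space valued functions by
Minkowski's inequality. As $\sqrt{3e}/8<1/e$, the function $U''=\sum_{j>k}U_j$ satisfies
$\Vert U''\Vert_{L_4}\leq N^{1/4}e^{-k}$. Take $F=(U-U'')(U-U'')^*$. At each point
$\Vert F-UU^*\Vert_2\leq2\Vert U''\Vert_2+\Vert U''\Vert_2^2$, and the estimate follows.
\end{proof}

\begin{lemma}\label{l:rank}
Let $\Lambda,L$ be positive integers, $\eta=e^{-\Lambda}$ and $\rho=2^{-16}/\Lambda$.
Suppose that $\Omega\subset\{\pm1\}^\nu$ and $\xi_1,\ldots,\xi_M\in[-1,1]^\nu$ satisfy
\begin{equation}\label{e:h1}
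\nu\leq L/\eta^3,\qquad M\geq e^{6\Lambda^2L},\qquad
\bP(g\notin\Omega)\leq e^{-4\Lambda L},
\end{equation}
and, for all $a\neq b$,
\begin{equation}\label{e:h2}
\Vert\xi_a\Vert^2\leq L/\eta,\qquad|\langle\xi_a,\xi_b\rangle|\leq L/20,\qquad
\sum_i\xi_{ai}^2\xi_{bi}^2\leq L/20.
\end{equation}
Let $h_a:\{\pm1\}^\nu\to[-1,1]$ have degree at most $L$ and satisfy
$h_a(\rho\xi_a)\leq-\delta$ for all $a$. If there are $A(g),B_a\in\fB(\bC^N)_+$ with
$h_a(g)=\Tr(A(g)B_a)$ for all $g\in\Omega$ and all $a$, then
$40N^{3/2}\geq\delta e^{L/4}$.
\end{lemma}
\begin{proof}
Compressing to the range of $\sum_aB_a$ and applying a congruence, we may assume that
the mean of the $B_a$ is $I$. Then $\Tr A(g)\leq1$ on $\Omega$. Put $A=0$ outside
$\Omega$, and let $F$ be given by Lemma \ref{l:smooth} with $k=2\Lambda L$ and
$q=4\Lambda$. Write $F=F'+F''$, where $F'$ consists of the terms of degree at most $L$.
Since $F(\xi_a)$ is an average of positive matrices,
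\begin{equation}\label{e:pos}
0\leq\Tr(F'(\xi_a)B_a)+\Tr(F''(\xi_a)B_a).
\end{equation}
We estimate the two terms. Note that for every $J$
\begin{equation}\label{e:diag}
\sum_{|S|\leq J}(\xi_a^S)^2\leq\eta^{-J}\prod_i(1+\eta\xi_{ai}^2)\leq e^{\Lambda J+L}.
\end{equation}

We have $\Tr\bigl((T_\rho A)B_a\bigr)=T_\rho(1_\Omega h_a)$, and $h_a$ has degree at most
$L$. Hence
$$\Vert\Tr(F'B_a)-T_\rho h_a\Vert_{L_2}\leq\Vert\Tr(FB_a)-T_\rho h_a\Vert_{L_2}
\leq(3\sqrt N\Tr B_a+1)e^{-2\Lambda L}.$$
The Cauchy--Schwarz inequality and (\ref{e:diag}) with $J=L$ now give
\begin{equation}\label{e:low}
\Tr(F'(\xi_a)B_a)\leq-\delta+(3\sqrt N\Tr B_a+1)e^{-\Lambda L}.
\end{equation}

Next consider the Gram matrix $W_{ab}=\sum_{L<|S|\leq2k}\xi_a^S\xi_b^S$. By
(\ref{e:diag}) and (\ref{e:h1}), $W_{aa}\leq Me^{-L}$. For $a\neq b$ put
$w_i=\xi_{ai}\xi_{bi}$. On the circle $|z|=e$,
$$\Bigl|\prod_i(1+zw_i)\Bigr|\leq
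\exp\Bigl(e\Bigl|\sum_iw_i\Bigr|+\frac{e^2}2\sum_iw_i^2\Bigr)\leq e^{L/2}.$$
By Cauchy's estimates, $|W_{ab}|\leq e^{L/2}\sum_{j>L}e^{-j}\leq e^{-L/2}$. So
$\Vert W\Vert\leq2Me^{-L/2}$. Since $\Vert F\Vert_{L_2}\leq4\sqrt N$, we obtain
$$\frac1M\sum_a\Vert F''(\xi_a)\Vert_2^2\leq
\frac{\Vert W\Vert}M\Vert F\Vert_{L_2}^2\leq32Ne^{-L/2}.$$
By Markov's inequality, some $a$ satisfies both $\Tr B_a\leq3N$ and
$\Vert F''(\xi_a)\Vert_2\leq10\sqrt Ne^{-L/4}$. For this $a$, (\ref{e:pos}) and
(\ref{e:low}) yield $0\leq-\delta+40N^{3/2}e^{-L/4}$.
\end{proof}

We now produce data to which Lemma \ref{l:rank} applies. Let $\bM_n$ be the space of
real $n\times n$ matrices. For square matrices of any order let $\tau$ be the
normalized trace, $\langle X,Y\rangle=\tau(XY^\rT)$ and $|X|=\langle X,X\rangle^{1/2}$. On
$(\bM_n)^K$ we use the mean of the $K$ inner products. Given
$O_s,O_s'\in SO(n)$ for $s=1,\ldots,K$, define
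$$v(U)=(UO_sUO_s'U)_{s=1}^K\in(\bM_n)^K,\qquad U\in\bM_n.$$

\begin{lemma}\label{l:random}
There are absolute constants $\Lambda,K\in\mathbb N$ and $C_1\geq1$ with the following
property. Let $\eta,\rho$ be as in Lemma \ref{l:rank}, let $n$ be sufficiently large,
and put $L=\lceil2^{42}\Lambda^2\eta n^2\rceil$. There exist
$\nu,M,\Omega,\xi_1,\ldots,\xi_M$ satisfying (\ref{e:h1}) and (\ref{e:h2}), matrices
$O_s,O'_s,U_1,\ldots,U_M\in SO(n)$, and a linear map $G:\bR^\nu\to(\bM_n)^K$ such that
\begin{enumerate}
\item[(i)] $\Vert G\Vert\leq C_1$, and $|Gg|\leq C_1n$ for all $g\in\{\pm1\}^\nu$;
\item[(ii)] $\langle Gg,v(U)\rangle\leq4n$ whenever $g\in\Omega$ and $\Vert U\Vert\leq1$;
\item[(iii)] $\langle G(\rho\xi_a),v(U_a)\rangle\geq16n$ for all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $M=\lceil e^{6\Lambda^2L}\rceil$ and $\nu=\lfloor L/\eta^3\rfloor$. Thus
$\log M\leq C\Lambda^4\eta n^2$. We use concentration of measure
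\cite[Theorem 5.17]{Mec19}: on a product of copies of $SO(n)$, a function which is
$\ell$-Lipschitz for the $\ell_2$-sum of the norms $\Vert\cdot\Vert_2$ deviates from its
mean by more than $t$ with probability at most $2\exp(-cnt^2/\ell^2)$.

Let $\kappa=(\eta/80)^{1/3}$. For independent Haar distributed $U_a$, the inequality
$|\langle U_a,U_b\rangle|\leq\kappa$ fails with probability at most
$2\exp(-c\kappa^2n^2)$. If $\Lambda$ is large, $\Lambda^4\eta$ is much smaller than
$\kappa^2$, so we can fix $U_a$ for which it holds for all $a\neq b$.

Now choose $O_s,O_s'$ independent and Haar distributed, and write $v_a=v(U_a)$. These
are unit vectors. Using $\bE\,OXO^\rT=\tau(X)I$ twice, we get
$\bE\langle v_a,v_b\rangle=\langle U_a,U_b\rangle^3$. As a function on $SO(n)^{2K}$,
the inner product $\langle v_a,v_b\rangle$ is $3/\sqrt{Kn}$-Lipschitz. It therefore
deviates from its mean by more than $\eta/80$ with probability at most
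$2\exp(-cK\eta^2n^2)$. Taking $K$ large in terms of $\Lambda$, we can fix $O_s,O_s'$ with
$$|\langle v_a,v_b\rangle|\leq\eta/40\qquad(a\neq b).$$

Let $\Gamma:(\bM_n)^K\to\bR^\nu$ have independent standard Gaussian entries in
orthonormal coordinates. Put
$$G=\nu^{-1/2}\Gamma^\rT,\qquad
\xi_a=\vartheta\operatorname{sign}(\Gamma v_a),\qquad
\vartheta^2=\frac L{\eta\nu}\leq2\eta^2,$$
and let $\Omega$ be the set of those $g$ for which the inequality in (ii) holds for all
contractions $U$. We check that each required property holds with probability tending
to $1$ as $n\to\infty$. Both dimensions of $\Gamma$ are constant multiples of $n^2$, up
to rounding, so (i) follows from the usual bound on the norm of a Gaussian matrix.

In (\ref{e:h2}), $\Vert\xi_a\Vert^2=L/\eta$ and
$\sum_i\xi_{ai}^2\xi_{bi}^2=\vartheta^4\nu\leq2\eta L\leq L/20$. The number
$\vartheta^{-2}\langle\xi_a,\xi_b\rangle$ is a sum of $\nu$ independent signs with mean
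$\frac2\pi\arcsin\langle v_a,v_b\rangle$, which has modulus at most $\eta/40$. By
Hoeffding's inequality, the middle condition in (\ref{e:h2}) fails with probability at
most $2\exp(-cL/\eta)$. This is $o(M^{-2})$ when $\Lambda$ is large.

By Gaussian concentration, $\sum_i|(\Gamma v_a)_i|\geq\nu/2$ except with probability
$e^{-c\nu}=o(M^{-1})$. In that case
$\langle G(\rho\xi_a),v_a\rangle\geq\frac12\rho\sqrt{L/\eta}\geq16n$, which is (iii).

Finally fix $g$. Then $Gg$ is a standard Gaussian vector. For contractions $U,U'$ we have
$|v(U)|\leq1$ and $|v(U)-v(U')|\leq3|U-U'|$. If $X$ is an $n\times n$ matrix with standard
Gaussian entries, the Sudakov--Fernique inequality gives
$$\bE\sup_{\Vert U\Vert\leq1}\langle Gg,v(U)\rangle\leq
\frac3{\sqrt n}\,\bE\sup_{\Vert U\Vert\leq1}\Tr(XU^\rT)\leq3\,\bE\Vert X\Vert_2\leq3n.$$
By Gaussian concentration, $g\notin\Omega$ with probability at most $e^{-n^2/2}$. By
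Markov's inequality, the complement of $\Omega$ has measure at most $e^{-n^2/4}$ with
probability tending to $1$. For large $\Lambda$ this is less than $e^{-4\Lambda L}$.
\end{proof}

We fix these objects and put $m=4Kn$. The next lemma replaces the cubic map $v$ by a
linear map and a concave quadratic penalty.

\begin{lemma}\label{l:gadget}
There are $Z_0\in\bM_m$ with $\Vert Z_0\Vert\leq1$ and linear maps $\Pi:\bM_m\to\bM_m$ and
$u:\bM_m\to(\bM_n)^K$ such that the function
$$\mathcal E(Z)=1+|Z_0|^2-2\langle Z_0,Z\rangle-|\Pi Z|^2$$
has the following properties.
\begin{enumerate}
\item[(i)] For each orthogonal $U\in\bM_n$ there is an orthogonal $Z\in\bM_m$ with
$\mathcal E(Z)=0$ and $u(Z)=v(U)$.
\item[(ii)] If $\Vert Z\Vert\leq1$, then $\Vert\Pi Z\Vert\leq2$, $|u(Z)|\leq\sqrt2$ and
$\mathcal E(Z)\geq0$. Moreover, $|u(Z)-v(U)|\leq100\sqrt{\mathcal E(Z)}$ for some
$U\in\bM_n$ with $\Vert U\Vert\leq\sqrt2$.
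\end{enumerate}
\end{lemma}
\begin{proof}
For a tuple $w=(U,P_1,R_1,\ldots,P_K,R_K)$ of elements of $\bM_n$ put
$$H(w)=\frac1{\sqrt2}\bigoplus_{s=1}^K\left[
\begin{pmatrix}I&U\\UO_s&-P_s\end{pmatrix}\oplus
\begin{pmatrix}I&U\\P_sO_s'&-R_s\end{pmatrix}\right].$$
Let $Z_0=H(0)$. The map $w\mapsto H(w)-Z_0$ is linear and injective, and its range is
orthogonal to $Z_0$. Let $\Pi$ be the orthogonal projection onto this range. Define $w(Z)$
by $\Pi Z=H(w(Z))-Z_0$, and let $u(Z)$ be the part $(R_1,\ldots,R_K)$ of $w(Z)$. Writing
$H=H(w(Z))$, we have
\begin{equation}\label{e:pen}
\mathcal E(Z)=(1-|Z|^2)+|Z-H|^2.
\end{equation}
For (i) take $P_s=UO_sU$, $R_s=P_sO_s'U$ and $Z=H(w)$. This matrix is orthogonal.

Now let $\Vert Z\Vert\leq1$. Each block of $H(w)-Z_0$ involves at most one component of
$w$. Hence each component of $w(Z)$ is an arithmetic mean of blocks of $\sqrt2Z$,
multiplied by orthogonal matrices. It follows that all components have norm at most
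$\sqrt2$. Consequently $|u(Z)|\leq\sqrt2$, $\Vert\Pi Z\Vert\leq2$ and $\Vert H\Vert\leq3$.
Since $|I-ZZ^\rT|^2\leq1-|Z|^2$, formula (\ref{e:pen}) gives $\mathcal E(Z)\geq0$ and
$$|HH^\rT-I|\leq4|H-Z|+|ZZ^\rT-I|\leq5\sqrt{\mathcal E(Z)}.$$
Let $H_0=\frac1{\sqrt2}\left(\begin{smallmatrix}I&U\\X&-W\end{smallmatrix}\right)$ be one
of the $2K$ summands of $H$. The first block column of $H_0H_0^\rT-I$ consists of
$(UU^\rT-I)/2$ and $(X-WU^\rT)/2$. From
$$W-XU=(WU^\rT-X)U+W(I-U^\rT U)$$
we get $|W-XU|\leq8|H_0H_0^\rT-I|$. Let $\epsilon_s,\epsilon'_s$ be the values of
$|H_0H_0^\rT-I|$ for the two summands with index $s$. Then
$|R_s-UO_sUO'_sU|\leq8\sqrt2\,\epsilon_s+8\epsilon'_s$. Squaring and averaging over $s$
gives $|u(Z)-v(U)|^2\leq384\,|HH^\rT-I|^2\leq10^4\mathcal E(Z)$.
\end{proof}

The following two lemmas describe the two tensor factors. The first of them is well
known.

\begin{lemma}\label{l:fermi}
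On a space $\cK_0$ of dimension $2^m$ there are selfadjoint operators $J_{ij}$,
$1\leq i,j\leq m$, such that $Z(\sigma)=(\Tr\sigma J_{ij})_{ij}$ is a contraction for every
state $\sigma$, and every orthogonal matrix in $\bM_m$ is of this form.
\end{lemma}
\begin{proof}
Let $\gamma_1,\ldots,\gamma_{2m}$ be anticommuting selfadjoint unitaries on $\cK_0$, and
put $J_{ij}=\mathrm i\gamma_i\gamma_{m+j}$. For real unit vectors $x,y$ the operator
$\sum x_iy_jJ_{ij}$ is unitary, so $\Vert Z(\sigma)\Vert\leq1$. If $Z$ is orthogonal, the
operators $S_i=\sum_jZ_{ij}J_{ij}$ are commuting selfadjoint unitaries. Moreover,
$\gamma_i$ anticommutes with $S_i$ and commutes with the other $S_j$. So the $S_i$ have a
common fixed unit vector. Its state satisfies $\langle Z,Z(\sigma)\rangle=1$, which forces
$Z(\sigma)=Z$.
\end{proof}

Let $\cH_0=L_2(\{\pm1\}^m\times\{\pm1\}^m)$. We denote the coordinates, and the operators of
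multiplication by them, by $x_i$ and $y_j$. Define the degree operator by
$\cN(x^Sy^T)=(|S|+|T|)x^Sy^T$. For $\lambda\geq3$ and $Y\in\bM_m$ put
$$\Theta(Y)=\frac{2\lambda}m\Bigl(\sum_{i,j}Y_{ij}x_iy_j-\lambda\cN\Bigr).$$
This operator is affine in $Y$, but its top eigenvalue is almost quadratic in $Y$,
uniformly in $m$.

\begin{lemma}\label{l:spin}
If $\Vert Y\Vert\leq1$, the largest eigenvalue of $\Theta(Y)$ differs from $|Y|^2$ by at
most $3/\lambda$.
\end{lemma}
\begin{proof}
Let $a_i=\partial/\partial x_i$ and $b_j=\partial/\partial y_j$, acting on multilinear
polynomials. Then $x_i=a_i+a_i^*$, $y_j=b_j+b_j^*$ and $\cN=\cN_x+\cN_y$, where
$\cN_x=\sum a_i^*a_i$ and $\cN_y=\sum b_j^*b_j$. Operators attached to different
coordinates commute, and $b_jb_j^*-b_j^*b_j\leq I$. So the operators
$t_i=\sum_jY_{ij}b_j$ satisfy
$$\sum_it_i^*t_i\leq\cN_y,\qquad\sum_it_it_i^*\leq\cN_y+m|Y|^2.$$
Write $\sum Y_{ij}x_iy_j=X_1+X_2$, where $X_1=\sum(a_i^*t_i+t_i^*a_i)$ and
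$X_2=\sum(t_ia_i+a_i^*t_i^*)$. Completing squares gives $X_1\leq\cN$ and, for $\mu>0$,
$$X_2\leq\mu\cN_x+\mu^{-1}(\cN_y+m|Y|^2).$$
The same bound holds with $x$ and $y$ interchanged. Average the two bounds and take
$\mu=2\lambda-3$. Since $1+(\mu+\mu^{-1})/2\leq\lambda$, we obtain
$$\Theta(Y)\leq\frac{2\lambda}{2\lambda-3}|Y|^2\leq|Y|^2+\frac3\lambda.$$

For the lower bound put $\alpha_j(x)=\frac1{2\lambda}\sum_iY_{ij}x_i$ and consider the unit
vector
$$\psi(x,y)=\prod_j\bigl(\cos\alpha_j(x)+y_j\sin\alpha_j(x)\bigr).$$
We have $\sum_j\bE\alpha_j^2=m|Y|^2/(4\lambda^2)$ and $\bE\alpha_j^4\leq3/(16\lambda^4)$.
Using $\alpha\sin2\alpha\geq2\alpha^2-\frac43\alpha^4$, we get
$$\langle\psi,(X_1+X_2)\psi\rangle=2\lambda\sum_j\bE(\alpha_j\sin2\alpha_j)
\geq\frac{m|Y|^2}\lambda-\frac m{2\lambda^3}.$$
Next, $\langle\psi,\cN_y\psi\rangle=\sum_j\bE\sin^2\alpha_j\leq m|Y|^2/(4\lambda^2)$. The
operator $I-2a_i^*a_i$ changes the sign of the variable $x_i$, so its expectation in $\psi$
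is $\prod_j\cos(Y_{ij}/\lambda)\geq1-\sum_jY_{ij}^2/(2\lambda^2)$. Hence also
$\langle\psi,\cN_x\psi\rangle\leq m|Y|^2/(4\lambda^2)$. Altogether
$\langle\psi,\Theta(Y)\psi\rangle\geq|Y|^2-\lambda^{-2}$.
\end{proof}

\begin{lemma}\label{l:test}
There are absolute constants $p_0,\beta\in(0,1)$, one-way tests $Q(g)$ on
$\cH_0\otimes\cK_0$ depending affinely on $g\in\{\pm1\}^\nu$, and product states
$z_1,\ldots,z_M$ such that
\begin{enumerate}
\item[(i)] $\Tr(Q(g)\sigma)\leq p_0$ for all $g\in\Omega$ and all separable states $\sigma$;
\item[(ii)] the affine function $p_a(g)=\Tr(Q(g)z_a)$ satisfies
$p_a(\rho\xi_a)\geq p_0+\beta$, and its gradient has norm at most $\beta C_1/n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_2=2500C_1^2$ and $\lambda=12C_2$. For $Z\in\bM_m$ put
\begin{align*}
f_g(Z)&=\tfrac1n\langle Gg,u(Z)\rangle-C_2\mathcal E(Z),\\
\Phi_g(Z)&=\Bigl(\tfrac1n\langle Gg,u(Z)\rangle
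-C_2\bigl(1+|Z_0|^2-2\langle Z_0,Z\rangle\bigr)\Bigr)I+4C_2\Theta(\tfrac12\Pi Z).
\end{align*}
Let $\Vert Z\Vert\leq1$. By Lemmas \ref{l:gadget} and \ref{l:spin}, the largest eigenvalue of
$\Phi_g(Z)$ is within $1$ of $f_g(Z)$. If $g\in\Omega$, then Lemmas \ref{l:random} and
\ref{l:gadget}, together with the homogeneity of $v$, give
\begin{equation}\label{e:sound}
f_g(Z)\leq8\sqrt2+100C_1\sqrt{\mathcal E(Z)}-C_2\mathcal E(Z)\leq13.
\end{equation}

To an affine function $\Phi(Z)=\Phi_0+\sum Z_{ij}\Phi_{ij}$ with selfadjoint values in
$\fB(\cH_0)$ associate the operator
$\widetilde\Phi=\Phi_0\otimes I+\sum\Phi_{ij}\otimes J_{ij}$. For states $\sigma',\sigma$
we have
\begin{equation}\label{e:subst}
\Tr\bigl(\widetilde\Phi(\sigma'\otimes\sigma)\bigr)=\Tr\bigl(\Phi(Z(\sigma))\sigma'\bigr).
\end{equation}
Write $\Phi_g=\Phi'_g+\Phi''$, where $\Phi''=-8C_2\lambda^2\cN/m$. The operator $\Phi''$ is
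diagonal in the basis of monomials, and each $\Phi_g'(Z)$ is a multiplication operator.
For all $g$ in the cube and all contractions $Z$, both have norm at most an absolute
constant $C_3\geq10$. Here we use Lemma \ref{l:random}(i) and the bound
$|\sum Y_{ij}x_iy_j|\leq m\Vert Y\Vert$. By (\ref{e:subst}) and Lemma \ref{l:fermi}, each of
$\widetilde\Phi_g'$ and $\widetilde\Phi''$ has the form $\sum_lE_l\otimes F_l$, where the
$E_l$ are the projections onto the vectors of an orthonormal basis and
$\Vert F_l\Vert\leq C_3$. Therefore
$$Q(g)=\frac12\cdot\frac{I+\widetilde\Phi'_g/C_3}2+
\frac12\cdot\frac{I+\widetilde\Phi''/C_3}2=\frac12I+\beta\widetilde\Phi_g,\qquad
\beta=\frac1{4C_3},$$
is a mean of two one-way tests, and so is a one-way test. By (\ref{e:sound}) and
(\ref{e:subst}), assertion (i) holds with $p_0=\frac12+14\beta$.

Let $Z_a$ correspond to $U_a$ as in Lemma \ref{l:gadget}(i). Choose a state $\sigma_a$ with
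$Z(\sigma_a)=Z_a$, and let $\sigma'_a$ be the state of a top eigenvector of
$\Theta(\frac12\Pi Z_a)$. Neither depends on $g$. For $z_a=\sigma_a'\otimes\sigma_a$ we obtain
$$p_a(g)=\tfrac12+\beta\bigl(\tfrac1n\langle Gg,v(U_a)\rangle+c_a\bigr)$$
with constants $|c_a|\leq1$. Now (ii) follows from Lemma \ref{l:random}(i) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t}]
We begin with the lower bound. Put
$$\delta=\frac{1-\varepsilon}4,\qquad
t=\left\lceil\frac5{\beta^2}\log\frac2\delta\right\rceil,\qquad
n=\left\lfloor\frac{\log d}{4Kt\log4}\right\rfloor.$$
Then $t$ is of order $r$, and $L$ is of order $n^2$, hence of order $(\log d)^2/r^2$. If the
constant in the assumption $\log d\geq Cr^2$ is large enough, then Lemma \ref{l:random}
applies and
\begin{equation}\label{e:par}
t\leq L,\qquad e^{-n^2/(18C_1^2)}\leq\delta/2,\qquad
40/\delta\leq e^{L/20},\qquad d^2\leq e^{L/10}.
\end{equation}

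Consider the test which performs $Q(g)$ on each of $t$ copies of $\cH_0\otimes\cK_0$ and
accepts when at least $(p_0+\beta/3)t$ of them accept:
$$Q_t(g)=\sum_{\substack{S\subset\{1,\ldots,t\}\\|S|\geq(p_0+\beta/3)t}}
\ \bigotimes_{i\in S}Q(g)\otimes\bigotimes_{i\notin S}(I-Q(g)).$$
It is a one-way test on $\cH_0^{\otimes t}\otimes\cK_0^{\otimes t}$, of degree at most $t$ in
$g$. Both factors have dimension at most $4^{mt}\leq d$. We embed them in $\cH$ and $\cK$ and
extend $Q_t(g)$ by zero. It remains a one-way test.

Let $g\in\Omega$, and perform the $t$ tests one after another on a state which is separable
between $\cH_0^{\otimes t}$ and $\cK_0^{\otimes t}$. Both $Q(g)$ and $I-Q(g)$ are separable
operators. Thus, given any earlier outcomes, the state of the remaining copies is still
separable, and the next test accepts with probability at most $p_0$. The number of acceptances
is therefore stochastically dominated by a binomial variable with parameters $t,p_0$. Local
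compressions preserve separability, so Hoeffding's inequality gives
\begin{equation}\label{e:sep}
\Tr(Q_t(g)\sigma)\leq e^{-2t\beta^2/9}\leq\delta/2
\end{equation}
for all $g\in\Omega$ and all separable states $\sigma$ on $\cH\otimes\cK$.

Now define functions on the cube with values in $[-1,1]$ by
$$h_a(g)=1-2\delta-\Tr\bigl(Q_t(g)z_a^{\otimes t}\bigr).$$
Let $g$ have independent coordinates with mean $\rho\xi_a$. By Lemma \ref{l:test}(ii),
Hoeffding's inequality and (\ref{e:par}), we have $p_a(g)\geq p_0+2\beta/3$ except with
probability $\delta/2$. For such $g$, the test $Q_t(g)$ rejects $z_a^{\otimes t}$ with
probability at most $e^{-2t\beta^2/9}\leq\delta/2$. Taking expectations,
\begin{equation}\label{e:neg}
h_a(\rho\xi_a)\leq-\delta.
\end{equation}

Suppose that $\fC\subset\fP$ has size $N$ and detects all states with
$D_\to(\omega)>\varepsilon$. Let $\fC'$ be the sum of $\fC$ and the cone of completely positive
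maps. It is contained in $\fP$ and has size at most $N+d^2$. Its dual consists of the
nonnegative multiples of the states which $\fC$ does not detect. For any such state $\omega$ and
any $g\in\Omega$, inequality (\ref{e:sep}) gives
$\Tr(Q_t(g)\omega)\leq\varepsilon+\delta=1-3\delta$. By the bipolar theorem,
$(1-3\delta)I-Q_t(g)$ lies in the closure of $\fC'$. Since $\fC'$ contains all positive
operators, it follows that
$$\phi_g=(1-2\delta)I-Q_t(g)\in\fC'\qquad(g\in\Omega).$$
The product states $z_a^{\otimes t}$ belong to the dual of $\fC'$, and
$\langle\phi_g,z_a^{\otimes t}\rangle=h_a(g)$. Lemma \ref{l:fact} thus provides a
factorization $h_a(g)=\Tr(A(g)B_a)$, $g\in\Omega$, by positive matrices of order $N+d^2$. In view
of (\ref{e:par}) and (\ref{e:neg}), Lemma \ref{l:rank} gives $(N+d^2)^{3/2}\geq e^{L/5}$. Hence
$$N\geq e^{2L/15}-e^{L/10}\geq e^{L/10}\geq\exp\bigl(c(\log d)^2/r^2\bigr).$$

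It remains to recall why the upper bound holds. A state is $k$-extendible on $\cK$ if it is the
marginal of a state on $\cH\otimes\cK^{\otimes k}$ invariant under permutations of the copies of
$\cK$. These states generate a closed cone containing $\fS$. Its dual $\fC_1\subset\fP$ is given
by the condition $\sum_{i=1}^kC_\phi^{(i)}\geq0$, where $C_\phi^{(i)}$ acts on $\cH$ and the
$i$-th copy of $\cK$. The map $\phi\mapsto\sum_iC_\phi^{(i)}$ is injective, as one sees on vectors
$x\otimes y^{\otimes k}$, so $\fC_1$ has size at most $d^{k+1}$. Define $\fC_2$ with the roles of
$\cH$ and $\cK$ interchanged. A state $\omega$ not detected by $\fC_1+\fC_2$ is $k$-extendible on
each side. By \cite{BCY11}, such a state satisfies $D_\to(\omega)\leq C\sqrt{(\log d)/k}$. Taking
$k=\lceil C^2\varepsilon^{-2}\log d\rceil$ gives $N_\to(d,\varepsilon)\leq2d^{k+1}$, as required.
\end{proof}

\begin{thebibliography}{99}
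\bibitem{AS17} G. Aubrun and S. Szarek, {\em Dvoretzky's theorem and the complexity of
entanglement detection}, Discrete Analysis 2017:1.
\bibitem{BHK19} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra and A. Potechin, {\em A
nearly tight sum-of-squares lower bound for the planted clique problem}, SIAM J. Comput.
{\bf 48} (2019).
\bibitem{BS10} S. Beigi and P. W. Shor, {\em Approximating the set of separable states using the
positive partial transpose test}, J. Math. Phys. {\bf 51} (2010), 042202.
\bibitem{BCY11} F. G. S. L. Brand\~ao, M. Christandl and J. Yard, {\em Faithful squashed
entanglement}, Comm. Math. Phys. {\bf 306} (2011), 805--830; erratum, {\bf 316} (2012).
\bibitem{CD10} J. Chen and A. Drucker, {\em Short multi-prover quantum proofs for SAT without
entangled measurements}, arXiv:1011.0716.
\bibitem{DPS04} A. C. Doherty, P. A. Parrilo and F. M. Spedalieri, {\em A complete family of
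separability criteria}, Phys. Rev. A {\bf 69} (2004), 022308.
\bibitem{Faw21} H. Fawzi, {\em The set of separable states has no finite semidefinite
representation except in dimension $3\times2$}, Comm. Math. Phys. {\bf 386} (2021).
\bibitem{GHR26} S. Gharibian, C. Hecht and D. Rudolph, {\em Semidefinite extension complexity of
the separable set, with applications to approximate disentanglers}, arXiv:2609.09033.
\bibitem{GPT13} J. Gouveia, P. A. Parrilo and R. R. Thomas, {\em Lifts of convex sets and cone
factorizations}, Math. Oper. Res. {\bf 38} (2013), 248--264.
\bibitem{HM13} A. W. Harrow and A. Montanaro, {\em Testing product states, quantum Merlin-Arthur
games and tensor optimization}, J. ACM {\bf 60} (2013), article 3.
\bibitem{HNW19} A. W. Harrow, A. Natarajan and X. Wu, {\em Limitations of semidefinite programs
for separable states and entangled games}, Comm. Math. Phys. {\bf 366} (2019).
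\bibitem{JWX26} F. G. Jeronimo, P. Wu and H. Xu, {\em Optimal quantum de Finetti theorems via
argmax rounding}, arXiv:2608.02590.
\bibitem{KL26} P. K. Kothari and A. D. Lin, {\em Exponential lower bounds on semidefinite
programming relaxations for CSPs}, arXiv:2612.02300.
\bibitem{LRS15} J. R. Lee, P. Raghavendra and D. Steurer, {\em Lower bounds on the size of
semidefinite programming relaxations}, Proc. STOC 2015; arXiv:1411.6317.
\bibitem{Mar13} M. Marciniak, {\em Rank properties of exposed positive maps}, Linear Multilinear
Algebra {\bf 61} (2013), 970--975.
\bibitem{Mec19} E. S. Meckes, {\em The Random Matrix Theory of the Classical Compact Groups},
Cambridge University Press, 2019.
\bibitem{NZ23} A. Natarajan and T. Zhang, {\em Quantum free games}, Proc. STOC 2023.
\bibitem{OD14} R. O'Donnell, {\em Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem{OAI26} OpenAI, {\em Exponential PSD rank of positively shifted matching matrices},
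preprint (2026), github.com/openai/math.
\bibitem{SPW15} J. Saunderson, P. A. Parrilo and A. S. Willsky, {\em Semidefinite descriptions of
the convex hull of rotation matrices}, SIAM J. Optim. {\bf 25} (2015).
\bibitem{ZR24} A. Zhao and N. C. Rubin, {\em Expanding the reach of quantum optimization with
fermionic embeddings}, Quantum {\bf 8} (2024).
\end{thebibliography}

\end{document}
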